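# Elementary equivalence of Galois groups versus isomorphism of fields

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A finitely generated field of characteristic zero is known to be rigid in two senses. Among finitely generated fields it is determined by its absolute Galois group [P1], [P2]. It is also determined by its elementary theory; this was asked and partly proved in [P3], and proved in full in [D–P]. Outside the case of number fields, we prove a statement which implies both: *the field is determined by one elementary sentence about its absolute Galois group, and this sentence mentions only the quotients of order at most 8.*

For a field $K$ with absolute Galois group $G_K$, let $\mathsf H(K)$ be the group $H^1(G_K,\mathbb Z/2)$, equipped with the binary relation
$$a\perp b\iff a\cup b=0 .$$
We regard $\mathsf H(K)$ as a first-order structure. Three remarks put it in context.

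1) If $\operatorname{char}K\ne2$, then $\mathsf H(K)=K^\times/K^{\times2}$, and $a\perp b$ says that the quaternion algebra $(a,b)$ splits. Thus $\mathsf H(K)$ is interpretable in $K$. It is the quadratic form scheme of $K$, and it is determined by the Witt ring; see [G–M], [M–S].

2) One has $a\perp b$ if and only if $a,b$ are the superdiagonal entries of a continuous homomorphism from $G_K$ to the unipotent upper triangular $3\times3$ matrices over $\mathbb F_2$. So $\mathsf H(K)$ is also interpretable in the system of finite quotients of $G_K$, in the sense of Cherlin–van den Dries–Macintyre [CDM], using only quotients of order $\le8$. We call two absolute Galois groups *elementarily equivalent* if these systems are.

3) $\mathsf H(K)$ does not determine a number field $K$. The number fields of a given degree yield only finitely many such structures up to isomorphism [PSCL].

We show that in characteristic zero there are no other exceptions.

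**Theorem A.** *Let $K$ be a finitely generated field of characteristic zero which is not a number field. There is a sentence $\theta_K$ such that for every finitely generated field $L$,*
$$\mathsf H(L)\models\theta_K\iff L\cong K .$$
*In particular, if $G_L$ and $G_K$ are elementarily equivalent, then $L\cong K$.*

**Theorem B.** *Let $K$ be as in Theorem A.*

(1) *The field $K$, together with the map $K^\times\to\mathsf H(K)$, is interpretable in $\mathsf H(K)$ with parameters. In transcendence degree one, a single interpretation without parameters works for all $K$.*

(2) *$\mathsf H(K)$ is bi-interpretable, with parameters, with the ring $\mathbb Z$. The theories of $\mathsf H(K)$ and of $G_K$ are undecidable.*

Pfister forms were brought into the subject in [P3]. The cohomological Hasse principles of Kato, Jannsen and Kerz–Saito were used to define valuations in [P4] and [D–P]. Those definitions, like Rumely's coding of finite sets [R], use the addition of the field, which is not available in $\mathsf H(K)$.

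Gładki–Marshall [G–M] used the rigid elements of [AEJ] to show that an *isomorphism* $\mathsf H(K)\cong\mathsf H(L)$ matches Abhyankar valuations, and deduced restrictions on the constant fields. By Theorem A, such an isomorphism, or an isomorphism of Witt rings, forces $K\cong L$. For function fields over algebraically closed fields, reconstruction from mod-$\ell$ data is treated by Topaz [T] and in the preprint [O]. Those results concern isomorphisms rather than elementary equivalence.

The proof has three steps. In Section 2 we define prime divisors in $\mathsf H(K)$. In Section 3 we reconstruct function fields of curves; the main point is a test for linear equivalence with modulus, which uses congruences at two primes. In Section 4 we pass to higher dimension by Hilbert's irreducibility theorem.

We do not settle the analogous questions in positive characteristic, where only the perfect closure can be expected, or over algebraically closed base fields.

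## 2. Detecting the prime divisors

The Kronecker dimension $\dim E$ of a field $E$ is its absolute transcendence degree, plus one if $\operatorname{char}E=0$. In this section $K$ is infinite and finitely generated, $\operatorname{char}K\ne2$, and $d=\dim K$. *Definable* means definable in $\mathsf H(K)$ by formulas depending only on $d$. We identify subgroups of $\mathsf H(K)$ with their preimages in $K^\times$. We write $[f]$ for the class of $f$, $Kv$ for the residue field of a valuation $v$, and $H^n(E)=H^n(G_E,\mathbb Z/2)$.

### A) Pfister forms

A nonsquare of $K$ is a unit with nonsquare residue at some non-dyadic discrete valuation, so it is not orthogonal to a uniformizer there. Hence $[-1]$ is the only $\varepsilon$ with $a\perp\varepsilon a$ for all $a$, and it is definable.

The form $\langle a,b\rangle$ represents $c$ if and only if $-ab\perp ac$. The values of $\langle a_1,\dots,a_n\rangle$ are those of the forms $\langle a_1,c\rangle$ with $c$ a nonzero value of $\langle a_2,\dots,a_n\rangle$. So value sets and isotropy of forms of a given dimension are definable.

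We call a cohomology class *torsion* if its cup product with $(-1)$ vanishes.

**Fact 2.1.** *Let $\operatorname{char}E\neq2$, and let $\alpha=(a_1,\dots,a_n)\in H^n(E)$ be a symbol, with Pfister form $q_\alpha=\bigotimes\langle1,-a_i\rangle$.*

(1) *$\alpha=0$ if and only if $q_\alpha$ is isotropic.*

(2) *If $\alpha\ne0$, then $\alpha$ vanishes over $E(\sqrt s)$ if and only if the pure subform of $q_\alpha$ represents $-s$.*

(3) *If $n\ge\dim E+2$, every torsion class in $H^n(E)$ is zero.*

Here (1) follows from the Milnor Conjecture, and (2) is then standard; see [EKM]. For (3), one has $H^n(E(\sqrt{-1}))=0$, and torsion classes are corestrictions from $E(\sqrt{-1})$.

It follows that $d+1$ is the largest length of a nonzero torsion symbol of $K$. To obtain one, take a regular closed point on a model of $K$ over a global subfield. Multiply the symbol of its $d-1$ parameters by a constant quaternion class which splits at the real places but not over the residue field. Thus $d$ is determined by a sentence.

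For a nonzero symbol $\alpha$ of length $d+1$ we put
$$\Sigma_\alpha=\{s:\alpha\text{ vanishes over }K(\sqrt s)\},\qquad T_\alpha=\{c:c\,\Sigma_\alpha=\Sigma_\alpha\}.$$
The $T_\alpha$ form a definable family of subgroups of $\mathsf H(K)$.

Suppose $d=1$. By the Brauer–Hasse–Noether theorem and weak approximation, $T_\alpha$ consists of the classes which are squares at all ramified places of $\alpha$. Therefore the maximal proper subgroups of the form $T_\alpha T_\beta$ are the groups of local squares at the non-complex places. The index is $2$, $4$ or $\ge8$, according as the place is real, finite non-dyadic, or dyadic. So places and ramification of quaternion algebras are definable, and a sentence distinguishes number fields from global function fields.

### B) Producing prime divisors

Now let $d\ge2$. A *prime divisor* is a valuation $v$ with $\dim Kv=d-1$. It is discrete, and $Kv$ is finitely generated. It is *geometric* if $\operatorname{char}Kv=0$, and *arithmetic* otherwise. We consider only those with $\operatorname{char}Kv\ne2$. Put
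$$U_v=\mathcal O_v^\times K^{\times2},\qquad U_v^1=(1+\mathfrak m_v)K^{\times2}.$$

**Lemma 2.2.** *If a torsion symbol $\alpha$ of length $d+1$ is nonzero over the completion $K_v$ at a prime divisor $v$, then $T_\alpha\subset U_v$.*

*Proof.* Let $v(c)$ be odd. Over $K_v(\sqrt c)$ the class $\alpha$ comes from a torsion class in $H^{d+1}(Kv)$, so it vanishes. Hence the pure subform represents $-c$ over $K_v$. By approximation there is $s\in\Sigma_\alpha$ such that $cs$ is a square in $K_v$. Then $cs\notin\Sigma_\alpha$. ∎

For the rest of this subsection $\operatorname{char}K=0$, $F$ is the constant field of $K$, and $r=d-1$. Let $t=(t_1,\dots,t_r)$ be a transcendence basis. Let $A$ be a quaternion class over $F$ whose set $R(A)$ of ramified places consists of finite non-dyadic primes. Then $(t)\cup A=(t_1,\dots,t_r)\cup A$ is a torsion symbol.

Let $Z(t,A)$ be the set of valuations $u$ of $K$ such that $u|_F\in R(A)$, all $u(t_i)\ne0$, and
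$$u\Big(\sum a_It^I\Big)=\min_I u(a_It^I)\quad\text{for all polynomials over }F.\tag{2.1}$$
This set is closed in the constructible topology, hence compact. Note that (2.1) passes to coarsenings.

**Lemma 2.3.** *Let $\alpha=(t)\cup A\ne0$. If $u(c-1)>0$ for all $u\in Z(t,A)$, then $c\in T_\alpha$.*

*Proof.* We use the following three results.

- For $L$ of transcendence degree $r$ over its constant number field $k$, the map $H^{r+2}(L)\to\prod_{\mathfrak P}H^{r+2}(Lk_{\mathfrak P})$ is injective, where $\mathfrak P$ runs over all places ([J], Theorem 0.4).
- Let $X$ be integral and regular of dimension $n\geq1$, and proper and flat over a finite field of odd characteristic or over the integers of a non-dyadic $p$-adic field. Then a nonzero class in $H^{n+1}$ of its function field has a nonzero residue at some point of codimension one ([K–S], Theorem 8.1).
- A function field over such a finite or $p$-adic field acquires a regular projective model after an extension of odd degree (Gabber; see [I–T]).

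Let $s\in\Sigma_\alpha$, and suppose that $\alpha\neq0$ over $L=K(\sqrt{cs})$. Then $\alpha\neq0$ over some $Lk_{\mathfrak P}$, and $\mathfrak P$ must lie over $R(A)$. Apply the last two results repeatedly to the successive residue fields, compose the valuations, and restrict to $L$. We get a valuation $u$ with finite residue field of odd characteristic, such that $\alpha\ne0$ over the henselization $L^h$.

In particular $u|_F\in R(A)$. Locally $A=(\pi,a)$, with $\pi$ a uniformizer and $a$ a unit of $F$. Symbols having two unit entries vanish over $L^h$, and $(x,x)=(x,-1)$. Hence the values of $t_1,\dots,t_r,\pi$ are independent modulo $2$, and so they are linearly independent. This gives $u|_K\in Z(t,A)$. Then $c$ and $cs$ are squares in $L^h$, hence so is $s$. This contradicts $\alpha\ne0$ over $L^h$. ∎

**Lemma 2.4.** *Let $\alpha=(t)\cup A$ and $\beta=(t')\cup B$ be nonzero. Let $z\in K^\times$ have positive value on $Z(t,A)$ and negative value on $Z(t',B)$. Suppose that $c$ is a unit at every coarsening, of a member of these sets, at which $z$ is a unit. Then $c\in T_\alpha T_\beta$.*

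*Proof.* For each $u$ in the two sets, $u(c)$ lies in the convex subgroup generated by $u(z)$. By compactness there is one $N$ with $|u(c)|<2N|u(z)|$ for all these $u$. Put
$$c_1=\frac{1+cz^{2N}}{1+z^{2N}} .$$
By Lemma 2.3, $c_1\in T_\alpha$ and $c/c_1\in T_\beta$. ∎

If $d=2$, we call an arithmetic prime divisor *good* if it is defined by a smooth fibre, over a non-dyadic prime of $F$, of a projective model of $K$.

**Proposition 2.5.** *Let $v$ be geometric or good. Then $U_v$ is a product of four groups $T_\alpha$, where the $\alpha$ are torsion symbols which are nonzero over $K_v$.*

*Proof.* Put $x'=(x-1)/(x+1)$ and $\mu(x)=x/(1+x^2)$. At a non-dyadic valuation, $\mu(x)/\mu(x')$ has value $|u(x)|$ if $u(x)\neq0$, and value $-|u(x')|$ if $u(x')\ne0$.

Let $v$ be geometric, with uniformizer $t_1$. Choose closed points $y,y'$ on a smooth affine model of $Kv$, distinct if $r>1$. Choose $v$-units $t_2,\dots,t_r$ whose residues are regular parameters at $y$, and such that the residues of $t_2',\dots,t_r'$ are regular parameters at $y'$. Choose $A,B$ such that $R(A),R(B)$ are disjoint, nonempty, and split completely in the residue fields of $y$ and $y'$. Then
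$$\alpha=(t_1,t_2,\dots,t_r)\cup A,\qquad\beta=(t_1,t_2',\dots,t_r')\cup B$$
have nonzero iterated residues. So $T_\alpha T_\beta\subset U_v$ by Lemma 2.2.

Take $\lambda\in F$ of positive value on $R(A)$ and negative value on $R(B)$, and apply Lemma 2.4 with
$$z=\lambda\prod_{i\ge2}\mu(t_i)/\mu(t_i').$$
If $z$ is a unit at one of the coarsenings considered there, so is each factor. By (2.1) that coarsening is trivial on $k=F(t_2,\dots,t_r)$. It is then either trivial, or one of the finitely many zeros and poles of $t_1$ on the curve $K|k$. Thus $T_\alpha T_\beta$ contains every element which is a unit at these zeros and poles.

Repeat the construction with a uniformizer whose divisor on $K|k$ shares only $v$ with that of $t_1$. By weak approximation, the product of the four groups is $U_v$.

Now let $v$ be good, lying over $\mathfrak p$. Choose a $v$-unit $t$ such that the residues of $t$ and $t'$ each have a simple zero at a place of odd degree. Take $R(A)=\{\mathfrak p,\mathfrak q\}$ and $R(B)=\{\mathfrak p,\mathfrak q'\}$ with $\mathfrak q\neq\mathfrak q'$. Then $\alpha=(t)\cup A$ and $\beta=(t')\cup B$ are nonzero over $K_v$. Let $z=\lambda\mu(t)/\mu(t')$, where $\lambda\in F$ has value $0$, $>0$, $<0$ at $\mathfrak p,\mathfrak q,\mathfrak q'$ respectively.

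The nontrivial coarsenings at which $z$ is a unit are extensions of the Gauss valuation of $F(t)$ at $\mathfrak p$. These form a finite set containing $v$. Repeat with an element which has the same residue as $t$ at $v$, and positive value at the other members of this set. Conclude as before. ∎

### C) Recognizing prime divisors

For a subgroup $T\subset K^\times$, call $x$ *rigid* if $T+xT\subset T\cup xT$. Let $B(T)$ be the set of those $x$ for which $x$ or $-x$ is not rigid. We use [AEJ], Theorem 2.16, in the following form: *if $B(T)$ is a group different from $\pm T$, then there is a valuation $v$ with $1+\mathfrak m_v\subset T$ and $\mathcal O_v^\times\subset B(T)$.*

For a subgroup $U\subset\mathsf H(K)$ of index two, put
$$U^1=\{c\in U:\ b\perp c\text{ for some }b\notin U\}.$$
Consider the following two conditions, which are first-order in $U$.

(i) $U^1$ is a group, and $B(U^1)=U\ne\pm U^1$.

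(ii) For some torsion symbol $\alpha$ of length $d+1$, the form $q_\alpha$ stays anisotropic whenever its diagonal entries are multiplied by elements of $U^1$.

**Proposition 2.6.** *If $U$ satisfies* (i) *and* (ii)*, then $U=U_v$ and $U^1=U_v^1$ for a non-dyadic prime divisor $v$. Conversely, the groups $U_v$ of Proposition 2.5 satisfy* (i) *and* (ii)*.*

*Proof.* By (i) there is a valuation $v$, with value group $\Gamma$, such that $1+\mathfrak m_v\subset U^1$ and $\mathcal O_v^\times\subset U$. Write $c\in U^1$ as $x^2-by^2$ with $b\notin U$. The two terms have different values, and $-b\notin U$. So $c\in(1+\mathfrak m_v)K^{\times2}$, and $U^1$ equals this group. All elements with value outside $2\Gamma$ are therefore rigid. Hence $U=v^{-1}(2\Gamma)$ and $|\Gamma/2\Gamma|=2$.

By (ii), both residue forms of $q_\alpha$ are anisotropic. Indeed, a zero of a residue form lifts after one entry is multiplied by a principal unit. One of these diagonal forms has dimension $\ge2^d$. If $\operatorname{char}Kv=2$, this is impossible, since then $[Kv:(Kv)^2]\le2^{d-1}$.

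So $v$ is non-dyadic, and over the henselization $0\ne\alpha=\alpha_0+(\pi)\cup\alpha_1$. Here $v(\pi)\notin2\Gamma$, and $\alpha_0\in H^{d+1}(Kv)$ and $\alpha_1\in H^d(Kv)$ are torsion. Fact 2.1(3) gives $\dim Kv\ge d-1$. By Abhyankar's inequality, $v$ is a prime divisor.

Conversely, let $U=U_v$. Taking residues shows $U^1\subset U^1_v$. Every class in $U_v^1$ has a representative $c$ with $v(1-c)=1$, and $1-c\perp c$. So $U^1=U_v^1$. Elements of odd value are rigid. A unit $x$ is not rigid: $Kv$ is Hilbertian, so some $1+\bar x y^2$ is neither a square nor $\bar x$ times a square. This gives (i). Any of the symbols in Proposition 2.5 gives (ii). ∎

Call $v$ *visible* if $U_v$ is a product of four groups $T_\alpha$ and satisfies (i) and (ii). The visible prime divisors form a definable family. For such $v$ we can interpret $\mathsf H(Kv)=U_v/U_v^1$, because two residue classes are orthogonal exactly when they have orthogonal lifts.

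Further, $\operatorname{char}K=0$ if and only if a succession of visible prime divisors leads to a number field. So this is expressed by a sentence, which can also be applied to the residue fields.

A *chain of length $i$* is a composite $w$ of $i$ successive geometric prime divisors. Let $U_w=\mathcal O_w^\times K^{\times2}$, and write $b\mapsto b|_w$ for the residue map $U_w\to\mathsf H(Kw)$. Summarizing:

**Theorem 2.7.** *Having characteristic zero and dimension $d$ is expressed by a sentence about $\mathsf H(K)$. For such $K$, the chains $w$ of a given length, the groups $U_w$, the structures $\mathsf H(Kw)$ and the residue maps are uniformly interpretable. If $d=2$, the same holds for a family of arithmetic prime divisors containing all the good ones.*

Let $\mathsf H_0(K)$ be the intersection of the $U_v$ over all geometric $v$. It will serve as a substitute for the constants.

**Lemma 2.8.** *Let $\operatorname{char}K=0$.*

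(1) *The image of $F^\times$ has finite index in $\mathsf H_0(K)$, and $\mathsf H_0(K)\subset U_w$ for all chains $w$.*

(2) *Fix chains $w,w'$. For almost all prime numbers $p$ the following holds: if $h\in\mathsf H_0(K)$, $h|_w=[p]$ and $h|_{w'}=[p']$ with $p'$ a prime number, then $p'=p$.*

*Proof.* On a smooth projective model $X$, the divisor of $h\in\mathsf H_0(K)$ is divisible by $2$. Thus $h$ is locally a unit times a square, and $\mathsf H_0(K)/F^\times$ embeds in the finite group $\operatorname{Pic}(X)[2]$.

For (2), write $h=h_0\eta$, with $h_0\in F^\times$ and $\eta$ in a fixed finite set. Then $\eta|_w$ and $\eta|_{w'}$ are square classes of the constant fields of $Kw$ and $Kw'$, taken from a finite list. Exclude those $p$ which ramify in these number fields, or above which a class in the list has odd order. For the remaining $p$, the element $h_0$ has odd order at all primes above $p$. Hence so does $p'$. ∎

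## 3. Function fields of curves

In this section $K=F(C)$, where $C$ is a smooth, projective, geometrically connected curve over a number field $F$. *Point* means closed point. By Theorem 2.7 and 2.A, we can speak about the points $P$ and about the places of the fields $F(P)$. All formulas below are independent of $K$.

### A) Finite sets

We shall use the following observation twice.

$(*)$ *Let $K_1=K_0(s)$ be a finite extension of function fields in one variable in characteristic zero, with $s$ nonconstant. For almost all $a\in\mathbb Z$, every zero of $s-a$ is unramified and of residue degree one over $K_0$.*

Indeed, at almost all points of $K_0$ the integral closure of the local ring is étale and generated by $s$.

**Lemma 3.1.** *Each $b\in\mathsf H(K)$ is a square at infinitely many points. If $b\ne b'$, there are infinitely many points at which exactly one of $b,b'$ is a square.*

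*Proof.* It suffices to find, for $b'\notin\{1,b\}$, infinitely many points at which $b$ is a square and $b'$ is not. Write $K(\sqrt b)=K(s)$ with $s$ nonconstant. By Hilbert's theorem, for infinitely many $a\in\mathbb Z$ the fibre $s=a$ is one point, at which $b'$ is a nonsquare. By $(*)$, almost all these points have the same residue field as their images in $C$. ∎

**Proposition 3.2.** *For each $n$, the finite $n$-ary relations on $\mathsf H(K)$ form a uniformly definable family.*

*Proof.* The *support* of a class is the finite set of points where it has odd order. Every finite set $\Sigma$ of points is the intersection of two supports.

Let $\Sigma=\Sigma_1\sqcup\dots\sqcup\Sigma_k$. Choose distinct large prime numbers $p_i$, and $c\in K$ taking the value $p_i$ on $\Sigma_i$. By Lemma 2.8(2), two points $P,P'\in\Sigma$ lie in the same part if and only if
$$ch\in U^1_P\cap U^1_{P'}\quad\text{for some }h\in\mathsf H_0(K).$$
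So we can quantify over finite equivalence relations on points.

To code a finite $n$-ary relation on points, attach a new point to each of its tuples as a label. Then use $n$ equivalence relations, the $i$-th of which joins each label to the $i$-th entry of its tuple.

Finally, let $b$ be a class, and $P$ a point at which it is a square. Only finitely many classes have the same support as $b$ and are squares at $P$. This follows from Lemma 2.8(1), since $\mathsf H(F)\to\mathsf H(F(P))$ has finite kernel. By Lemma 3.1, $b$ is therefore determined by its support, a finite set of points where it is a square, and a finite set where it is not. So finite lists of classes, and hence finite relations on classes, are coded by finite relations on points. ∎

We may now use weak second-order logic over $\mathsf H(K)$. In particular we have the ring $\mathbb Z$, cardinalities of finite sets, finite sequences, and the quantifier "for almost all". We can also form the free abelian group on a definable set, and the subgroup generated by a definable subset of a group.

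### B) Degrees and reduction

A *flag* is a pair $(P,\mathfrak P)$, with $\mathfrak P$ a finite prime of $F(P)$. The elements $\alpha\in H^3(K)$ are finite sums of symbols, so we can quantify over them. Their residues $\partial_v\alpha$ at visible $v$ are given by the usual formulas for symbols, and the local invariants of these residues are definable by 2.A. Let $\partial\alpha$ be the finite set of flags $(P,\mathfrak P)$ such that $\partial_P\alpha$ ramifies at $\mathfrak P$.

We use two reciprocity laws; see [Ka], §1.

(R1) The number of flags in $\partial\alpha$ over a given prime of $F$ is even. This holds because $\sum_P\operatorname{cor}_{F(P)|F}\partial_P\alpha=0$.

(R2) Let $v$ be good, and let $x$ be a closed point of the corresponding fibre. Then $\partial_v\alpha$ ramifies at $x$ if and only if an odd number of flags in $\partial\alpha$ have centre $x$.

**Lemma 3.3.** *Let $\mathfrak f,\mathfrak f'$ be flags over the same prime $\mathfrak p$ of $F$, at distinct points $P,P'$. For every prime $\mathfrak q\ne\mathfrak p$ there are flags $\mathfrak g,\mathfrak g'$ over $\mathfrak q$ at $P,P'$, and a class $\alpha$, with $\partial\alpha=\{\mathfrak f,\mathfrak f',\mathfrak g,\mathfrak g'\}$.*

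*Proof.* Fix a place of $\overline F$ over $\mathfrak p$. Choose geometric points $y,y'$ over $P,P'$ for which it induces $\mathfrak f,\mathfrak f'$. Over a finite extension $F_1$ of $F$, these points are rational and $y-y'=\operatorname{div}f+2D$. Let $A$ be a quaternion class over $F_1$ ramified exactly at the fixed place and at one prime over $\mathfrak q$. Take $\alpha=\operatorname{cor}_{KF_1|K}((f)\cup A)$. Corestriction commutes with residues and preserves local invariants. ∎

By (R1) and the lemma, flags at $P\ne P'$ lie over the same prime if and only if they belong to infinitely many four-element sets $\partial\alpha$ made of flags at $P,P'$. Two flags at one point can be compared through a second point. So lying over the same prime is definable. Hence so is
$$\deg P=[F(P):F],$$
the largest number of flags at $P$ over one prime.

Next choose classes $b_1,\dots,b_4$ for which there are points $P_1,\dots,P_4$ such that $b_i$ has odd order at $P_j$ exactly when $i=j$. Let $V$ be the set of visible arithmetic prime divisors $v$ such that $b_1,\dots,b_4$ are independent modulo $U_v^1$.

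Take a regular projective model $\mathcal C$ over $\mathcal O_F$ on which the divisors of representatives of the $b_i$ together have strict normal crossings. At a closed point, each $b_i$ is a unit times a monomial in two parameters. So at a non-dyadic $v$ centred there, the $b_i$ generate a group of order at most $8$ modulo $U_v^1$. Hence every $v\in V$ is defined by a vertical component of $\mathcal C$.

Conversely, for almost all $\mathfrak p$ the fibre is smooth and the $b_i$ remain independent on it. Thus, *up to a finite set, $V$ is the set of good prime divisors $v_{\mathfrak p}$ given by the fibres of $\mathcal C$.*

For $v=v_{\mathfrak p}$, Lemma 3.3 and (R2) give the following descriptions.

- A flag $\mathfrak f$ lies over $\mathfrak p$ if and only if $\partial_v\alpha=0$ for every $\alpha$ such that $\partial\alpha$ has no flag over the prime of $\mathfrak f$. (If $\mathfrak f$ lies over another prime, apply the lemma to two flags over $\mathfrak p$ with distinct centres.) We then say that $\mathfrak f$ lies *over $v$*.
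- Flags $\mathfrak f,\mathfrak f'$ over $v$, at distinct points, have the same centre on $\mathcal C$ if and only if there is $\alpha$ with $\partial_v\alpha=0$ such that $\mathfrak f,\mathfrak f'$ are exactly the flags of $\partial\alpha$ over $v$. We then say that they *meet*.

We use the same formulas for all $v\in V$. Their meaning at the finitely many exceptional $v$ will not matter.

### C) Linear equivalence with modulus

We regard finite sets of points as reduced divisors. For such a set $\mathfrak m\ne\emptyset$, let $K_{\mathfrak m}$ be the group of functions taking the value $1$ at every point of $\mathfrak m$. The divisor map is injective on $K_{\mathfrak m}$.

**Key Lemma.** *Let $\mathfrak m,D,D'$ be pairwise disjoint nonempty finite sets of points, with $\deg D=\deg D'$. The following are equivalent.*

(i) *$D-D'=\operatorname{div}f$ for some $f\in K_{\mathfrak m}$.*

(ii) *There is a finite $W\subset V$ such that for all distinct $v,v'\in V\setminus W$ there is an effective divisor $E$ of degree $\deg D$, disjoint from $\mathfrak m,D,D'$, satisfying:*

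&nbsp;&nbsp;(a) *no flag of $E$ meets a flag of $\mathfrak m$ over any member of $V\setminus W$;*

&nbsp;&nbsp;(b) *every flag of $D$ over $v$, and every flag of $D'$ over $v'$, meets a flag of $E$.*

*Proof.* Condition (ii) persists when $W$ is enlarged. So we may assume that $V\setminus W$ corresponds to the primes of a ring $\mathcal O=\mathcal O_F[1/2N]$. We may also assume that over $\mathcal O$ the model $\mathcal C$ is smooth, and the closures of $\mathfrak m,D,D'$ are étale and pairwise disjoint.

(i)⇒(ii). Enlarge $W$ so that $\operatorname{div}f$ has no vertical part over $\mathcal O$. Choose $\lambda\in\mathcal O$ congruent to $1$ at $v$ and to $0$ at $v'$. Let $E$ be the zero divisor of the section $\lambda f+(1-\lambda)$ of $\mathcal O(D')$. This section equals $1$ on the closure of $\mathfrak m$, which gives (a). The reduction of $E$ is that of $D$ at $v$, and that of $D'$ at $v'$, which gives (b). Since $\lambda\neq0,1$, the divisor $E$ is disjoint from $D$ and $D'$.

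(ii)⇒(i). Let $G$ be the generalized Jacobian of $\mathcal C$ over $\mathcal O$ with modulus $\mathfrak m$; see [S1]. It is an extension of the Jacobian $J$ by a torus. The group $\Lambda=G(\mathcal O)$ is finitely generated, by the theorems of Mordell–Weil and Dirichlet. A divisor of degree zero whose closure avoids that of $\mathfrak m$ defines an element of $\Lambda$, compatibly with reduction.

Let $x\in\Lambda$ be the class of $D-D'$. Then (i) says that $x=0$. Let $N_{\mathfrak p}\subset\Lambda$ be the kernel of reduction at $\mathfrak p$.

Take $E$ as in (ii), for $v=v_{\mathfrak p}$ and $v'=v_{\mathfrak q}$. The reduction of $D$ at $\mathfrak p$ is reduced, and by (b) it is contained in that of $E$. The degrees agree, so the two reductions are equal. The same holds for $D'$ at $\mathfrak q$. By (a), we can write $x=[D-E]+[E-D']$ in $\Lambda$. Therefore
$$x\in N_{\mathfrak p}+N_{\mathfrak q}\quad\text{for all primes }\mathfrak p\ne\mathfrak q\text{ of }\mathcal O.\tag{3.1}$$

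Suppose that $x\neq0$. We get a contradiction by Kummer theory, in the manner of [S2].

*Claim. There are $\mathfrak p$ and a prime number $\ell$, not below $\mathfrak p$, such that $\ell$ divides the order of $x \bmod\mathfrak p$.*

Let $\bar x$ be the image of $x$ in $J(F)$. If $\bar x=0$, then $x$ lies in the torus, and almost every $\mathfrak p$ will do. The same is true if $\bar x$ is a nonzero torsion point.

Suppose that $\bar x$ has infinite order, but odd order modulo every $\mathfrak p$. By Chebotarev's theorem, $\bar x$ becomes divisible by $2^k$ over $F_k=F(J[2^k])$. So its Kummer class comes from $H^1(\operatorname{Gal}(F_k|F),J[2^k])$. The Galois image on the $2$-adic Tate module contains a homothety $c\ne1$ [Bo]. As $c$ is central, $c-1$ kills all these cohomology groups. Hence a fixed nonzero multiple of $\bar x$ lies in $2^kJ(F)$ for all $k$. This contradicts the Mordell–Weil theorem, and proves the Claim.

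Let $n$ be the $\ell$-part of $|G(\mathcal O/\mathfrak p)|$. For $\mathfrak q\nmid\ell$ put
$$\Lambda_{\mathfrak q}=\{y\in\Lambda:\ y\bmod\mathfrak q\in nG(\mathcal O/\mathfrak q)\}.$$
This group contains $N_{\mathfrak q}$, and $x\notin\Lambda_{\mathfrak p}$. An element $y$ lies in $\Lambda_{\mathfrak q}$ exactly when Frobenius at $\mathfrak q$ fixes some $n$-th division point of $y$. So $\Lambda_{\mathfrak q}$ depends only on the Frobenius class of $\mathfrak q$ in the finite Galois extension $F(n^{-1}\Lambda)$, which is unramified at $\mathfrak q$.

By Chebotarev's theorem there is $\mathfrak q\ne\mathfrak p$ with $\Lambda_{\mathfrak q}=\Lambda_{\mathfrak p}$. Then (3.1) gives $x\in\Lambda_{\mathfrak p}$, a contradiction. ∎

Condition (ii) is first-order, and the parameters $b_i$ can be quantified away.

**Corollary 3.4.** *The groups $\operatorname{div}K_{\mathfrak m}$ are definable, uniformly in $\mathfrak m$.*

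*Proof.* By the Key Lemma it suffices to show that $K_{\mathfrak m}$ is generated by functions all of whose zeros and poles are simple.

Let $P\notin\mathfrak m$. Let $E$ be a reduced divisor of large degree which avoids $P$, $\mathfrak m$ and a prescribed finite set. By Riemann–Roch and Bertini, a general $g\in L(E-P)$ with $g|_{\mathfrak m}=1$ has only simple zeros and poles, and apart from $P$ these avoid the prescribed set. Multiplying any $f\in K_{\mathfrak m}$ successively by such functions or their inverses removes its multiple zeros and poles. ∎

### D) The field

The last step follows an idea of Uchida [U]: addition is determined by the multiplicative group together with its local data.

**Theorem 3.5.** *There is one interpretation without parameters which, for every finitely generated $K$ of transcendence degree one over $\mathbb Q$, yields in $\mathsf H(K)$ the field $K$ and the map $K^\times\to\mathsf H(K)$. Weak second-order logic over $K$ is available in it.*

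*Proof. The multiplicative group.* Let $M$ be the quotient of $\bigoplus_PK_{\{P\}}$ obtained by identifying, for all $P\neq P'$, the two copies of $K_{\{P,P'\}}$. It is interpretable by Corollary 3.4. We claim that the natural map $M\to K^\times$ is bijective.

It is onto, since every nonconstant function takes the value $1$ at some point. Now let $f_i\in K_{\{P_i\}}$ satisfy $\prod f_i=1$. Choose a further point $Z$ at which all $f_i$ are units. Choose $g_i$ equal to $1$ at all $P_j$, with $g_i(Z)=f_i(Z)$. In $M$ we may move $g_i$ to the summand $P_1$, and $f_i/g_i$ to the summand $Z$. The given element becomes $g=\prod g_i$ in the summand $P_1$, times $g^{-1}$ in the summand $Z$. As $g\in K_{\{P_1,Z\}}$, it is trivial.

So we have $K^\times$, the maps $\operatorname{ord}_P$, and the subgroups $K_{\{P\}}$. Hence we also have the evaluation maps onto the groups $F(P)^\times=\ker(\operatorname{ord}_P)/K_{\{P\}}$.

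*Addition.* Call a pair $(f,g)$ of nonconstant functions *complementary* if:

- $f$ and $g$ have the same polar divisor;
- all zeros of $g$ are simple, and $f=1$ at each of them;
- $g=1$ at some zero of $f$.

In that case $(1-f)/g$ has no poles and takes the value $1$, so $f+g=1$. Conversely, $(1-g,g)$ is complementary whenever $g$ is nonconstant with simple zeros. By Bertini, such a $g$ can be given any nonzero value at $P$.

Therefore $x,y\in F(P)^\times$ satisfy $x+y=1$ if and only if they are the values of a complementary pair. For arbitrary $f,g\in K^\times$, we have $f+g=1$ if and only if $f(P)+g(P)=1$ for almost all $P$. Since $-1$ is the element of order two, this defines addition.

*The map to $\mathsf H(K)$.* By Lemma 3.1, $[f]$ is the unique class which, for almost all $P$, is a square at $P$ exactly when $f(P)$ is a square. The last assertion follows from Proposition 3.2. ∎

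## 4. Proof of Theorem A and Theorem B

Let $L$ be finitely generated of transcendence degree $r\ge1$ over $\mathbb Q$. A *curve* of $L$ is a chain $w$ of length $r-1$; for $r=1$ this is the trivial valuation. By Theorems 2.7 and 3.5, the fields $Lw$ and their subrings $\mathbb Z_w\cong\mathbb Z$ are interpretable in $\mathsf H(L)$, uniformly in $w$.

**Fact 4.1.** *The isomorphisms $\mathbb Z_w\to\mathbb Z_{w'}$ are uniformly definable.*

*Proof.* Call prime numbers $p\in\mathbb Z_w$ and $p'\in\mathbb Z_{w'}$ *matched* if $h|_w=[p]$ and $h|_{w'}=[p']$ for some $h\in\mathsf H_0(L)$. By Lemma 2.8, every large $p$ is matched with itself and with no other prime. So positive integers $n\in\mathbb Z_w$ and $n'\in\mathbb Z_{w'}$ correspond if and only if, for all matched $p,p'$ with $p$ large, the $n$-th prime after $p$ is matched with the $n'$-th prime after $p'$. ∎

Thus one copy of $\mathbb Z$ serves all curves. We can quantify over polynomials $\Phi\in\mathbb Z[X_1,\dots,X_n]$, and evaluate them in every field $Lw$.

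Now fix $K=\mathbb Q(x_1,\dots,x_n)$, where all $x_j$ are transcendental and $x_1,\dots,x_r$ is a transcendence basis. Let $I\subset\mathbb Z[X_1,\dots,X_n]$ be the ideal of relations of $x$. Let $S\subset\mathbb Z$ be finite with $|S|\ge5$, and let $a_1,\dots,a_r\in S$. A tuple $e=(e_{j,a})_{j\le n,\,a\in S}$ in $\mathsf H(L)$ is called

- *separated*, if for each $(j,a)$ there is a geometric prime divisor at which $e_{j,a}$ has odd value, while all $e_{j,a'}$ with $a'\ne a$ have even value;
- *free*, if $e_{1,a_1},\dots,e_{r,a_r}$ are independent modulo $U_w$ for some chain $w$ of length $r$.

By generic smoothness we can choose $S$ and the $a_i$ so that the tuple $e^K=([x_j-a])$ in $\mathsf H(K)$ is separated and free. Almost any further integer may be added to $S$.

Let $\operatorname{Sol}(e)$ be the set of zeros $u\in L^n$ of $I$ with $[u_j-a]=e_{j,a}$ for all $j,a$. Call a curve $w$ *admissible* if all $e_{j,a}$ lie in $U_w$ and $e|_w$ is separated. Let $\Theta(e,b,\Phi)$ be the following formula:

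> For every admissible curve $w$ with $b\in U_w$, there is $u\in\operatorname{Sol}(e|_w)\subset(Lw)^n$ such that $\Phi(u)=0$ or $[\Phi(u)]=b|_w$.

**Lemma 4.2.** *For $\Phi\notin I$, the formula $\Theta(e^K,[\Phi(x)],\Phi)$ holds in $\mathsf H(K)$.*

*Proof.* Let $w$ be admissible. Suppose that the residue of some $x_j$ at $w$ were algebraic or infinite. Then $(x_j-a)/(x_j-a')$ would be a unit with constant residue for suitable $a\ne a'$ in $S$. This is impossible, since $e^K|_w$ is separated. So all $x_j$ have transcendental residues, and these residues form the required $u$. ∎

**Proposition 4.3.** *Let $e$ be separated and free in $\mathsf H(L)$.*

(1) *$\operatorname{Sol}(e)$ is finite, and each $u\in\operatorname{Sol}(e)$ defines an embedding $K\to L$, $x\mapsto u$.*

(2) *If $\Phi\notin I$ and $\Theta(e,b,\Phi)$ holds, then $b=[\Phi(u)]$ for some $u\in\operatorname{Sol}(e)$.*

*Proof.* Let $u\in\operatorname{Sol}(e)$. By freeness, $u_1,\dots,u_r$ are algebraically independent. The ideal of relations of $u$ contains $I$ and has the same dimension, so it equals $I$.

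Fix finitely many prime divisors witnessing that $e$ is separated. By weak approximation, choose $y_1,\dots,y_{r-1}\in L$ whose residues are algebraically independent at each of them. These divisors are then points of the smooth projective curve over $k=\mathbb Q(y_1,\dots,y_{r-1})$ with function field $L$.

Choose representatives $\varepsilon_{j,a}$ and $\beta$ of $e_{j,a}$ and $b$. Spread the curve out to a smooth projective family $\mathcal X\to B$, with $B$ open in $\mathbb A^{r-1}_{\mathbb Q}$. We may assume that the zeros and poles of the $\varepsilon_{j,a}$ and of $\beta$ together form a subscheme which is finite étale over $B$.

For a field-valued point $\xi$ of $B$, let $M(\xi)$ be the set of tuples $(u_j,g_{j,a},g)$ of rational functions on $\mathcal X_\xi$ such that $u$ is a zero of $I$ and
$$u_j-a=\varepsilon_{j,a}\,g_{j,a}^2,\qquad\Phi(u)=\beta g^2 .$$

Consider a component of a geometric fibre, of genus $\gamma$. Each $\varepsilon_{j,a}$ has a point of odd order on it, so $u_j$ is nonconstant, say of degree $\delta$. Let $s$ bound the number of zeros and poles of each $\varepsilon_{j,a}$. Then $u_j-a$ has at most $s$ zeros of odd order. The Hurwitz formula gives
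$$|S|\,(\delta-s)/2\le2\delta+2\gamma-2 .$$
Since $|S|\ge5$, the degree $\delta$ is bounded.

Moreover, $u_j$ gives a nonconstant map from the fixed cover obtained by adjoining the $\sqrt{\varepsilon_{j,a}}$ to the curve $Y_a^2=X-a$ $(a\in S)$. The latter has genus $\ge2$. By the theorem of de Franchis, there are only finitely many possibilities for $u_j$. Applied to the generic fibre, this completes (1).

Because the degrees are bounded, $M$ is parametrized by a constructible subset of a $B$-scheme of finite type, namely a product of schemes of morphisms to $\mathbb P^1$. Its fibres are finite. After shrinking $B$, we may thus regard $M$ as a finite étale $B$-scheme, possibly empty.

By Hilbert's theorem there is $\xi\in B(\mathbb Q)$ over which $\mathcal X$ and every component of $M$ have irreducible fibres. The parameters $y_i-y_i(\xi)$ at the generic point of $\mathcal X_\xi$ define a curve $w$ of $L$, with $Lw=\mathbb Q(\mathcal X_\xi)$. It is admissible, and $b\in U_w$.

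By $\Theta$, the scheme $M$ has a rational point over $\xi$. The component containing it must have degree one over $B$. Its generic point gives $u\in\operatorname{Sol}(e)$ with $\Phi(u)=\beta g^2$ for some $g\in L$. Finally $\Phi(u)\ne0$ by (1). ∎

*Proof of Theorem A.* Let $\theta_K$ be the conjunction of the following three statements.

1. The relation $\perp$ does not always hold. This excludes finite fields and fields of characteristic two.
2. The field has characteristic zero and dimension $r+1$, as expressed by Theorem 2.7.
3. There is a separated and free tuple $e$ such that for every $b$ there is $\Phi\notin I$ with $\Theta(e,b,\Phi)$.

The condition $\Phi\notin I$ is arithmetical, so $\theta_K$ is a first-order sentence. Every class of $\mathsf H(K)$ has the form $[\Phi(x)]$, so $\mathsf H(K)\models\theta_K$ by Lemma 4.2.

Conversely, let $\mathsf H(L)\models\theta_K$. By Proposition 4.3 there are finitely many subfields $K_1,\dots,K_m\subset L$, all isomorphic to $K$, such that
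$$L^\times=K_1^\times L^{\times2}\cup\dots\cup K_m^\times L^{\times2}.$$
The extensions $L|K_i$ are finite. Suppose that they are all proper. View $L|K_i$ as an extension of function fields in one variable. By $(*)$, infinitely many prime divisors of $K_i$ have two distinct unramified prolongations $v_i,v_i'$ to $L$. Choose these so that all $2m$ valuations are distinct.

Take $b\in L$ with $v_i(b)=1$ and $v_i'(b)=0$ for all $i$. Then $b$ lies in none of the groups $K_i^\times L^{\times2}$, a contradiction. So $L=K_i\cong K$ for some $i$. The assertion about Galois groups follows from Remark 2) of the Introduction. ∎

*Proof of Theorem B.* The uniform statement in transcendence degree one is Theorem 3.5.

In general, suppose that $[u_j-a]=[x_j-a]$ for infinitely many $a\in\mathbb Z$. On a fixed smooth model of $K$, for almost all of these $a$, there is a prime divisor along which $x_j-a$ has a simple zero and $u_j$ has no pole. Then $u_j-a$ vanishes there as well. So $u_j-x_j$ vanishes on infinitely many divisors, and $u_j=x_j$.

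As $\operatorname{Sol}(e^K)$ is finite, we can therefore enlarge $S$ until $\operatorname{Sol}(e^K)=\{x\}$. By Lemma 4.2 and Proposition 4.3, we then have for all $\Phi\notin I$
$$\Theta(e^K,b,\Phi)\iff b=[\Phi(x)].\tag{4.1}$$
The field $K$ is interpreted in $\mathbb Z$ as the field of fractions of $\mathbb Z[X_1,\dots,X_n]/I$, and (4.1) defines the map $K^\times\to\mathsf H(K)$. This proves (1).

The same presentation interprets $\mathsf H(K)$ in $\mathbb Z$. By (4.1), the resulting interpretation of $\mathsf H(K)$ in itself is definably isomorphic to the identity. The corresponding statement for an interpretation of $\mathbb Z$ in itself always holds; see [AKNS], §2. So $\mathsf H(K)$ and $\mathbb Z$ are bi-interpretable. Finally, Fact 4.1 interprets $\mathbb Z$ without parameters, which gives the undecidability in (2). ∎

## References

[AEJ] Arason, J. K., Elman, R. and Jacob, B., Rigid elements, valuations, and realization of Witt rings, J. Algebra **110** (1987), 449–467.

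[AKNS] Aschenbrenner, M., Khélif, A., Naziazeno, E. and Scanlon, T., The logical complexity of finitely generated commutative rings, Int. Math. Res. Not. (2020), 112–166.

[Bo] Bogomolov, F. A., Sur l'algébricité des représentations $\ell$-adiques, C. R. Acad. Sci. Paris **290** (1980), 701–703.

[CDM] Cherlin, G., van den Dries, L. and Macintyre, A., The elementary theory of regularly closed fields, manuscript; announced in Bull. Amer. Math. Soc. **4** (1981), 101–104.

[D–P] Dittmann, P. and Pop, F., Characterizing finitely generated fields by a single field axiom, Ann. of Math. **198** (2023), 1203–1227.

[EKM] Elman, R., Karpenko, N. and Merkurjev, A., *The algebraic and geometric theory of quadratic forms*, AMS Colloq. Publ. 56, 2008.

[G–M] Gładki, P. and Marshall, M., Witt equivalence of function fields over global fields, Trans. Amer. Math. Soc. **369** (2017), 7861–7881.

[I–T] Illusie, L. and Temkin, M., Gabber's modification theorem (log smooth case), Exposé X in Astérisque **363–364** (2014).

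[J] Jannsen, U., Hasse principles for higher-dimensional fields, Ann. of Math. **183** (2016), 1–71.

[Ka] Kato, K., A Hasse principle for two dimensional global fields, J. reine angew. Math. **366** (1986), 142–183.

[K–S] Kerz, M. and Saito, S., Cohomological Hasse principle and motivic cohomology for arithmetic schemes, Publ. Math. IHÉS **115** (2012), 123–183.

[M–S] Mináč, J. and Spira, M., Witt rings and Galois groups, Ann. of Math. **144** (1996), 35–60.

[O] OpenAI, Reconstruction of function fields from mod-$\ell$ Milnor K-theory, preprint (2026), github.com/openai/math.

[PSCL] Perlis, R., Szymiczek, K., Conner, P. E. and Litherland, R., Matching Witts with global fields, Contemp. Math. **155** (1994), 365–387.

[P1] Pop, F., On Grothendieck's conjecture of birational anabelian geometry, Ann. of Math. **139** (1994), 145–182.

[P2] Pop, F., Alterations and birational anabelian geometry, in *Resolution of singularities*, Progr. Math. 181, Birkhäuser 2000, 519–532.

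[P3] Pop, F., Elementary equivalence versus isomorphism, Invent. Math. **150** (2002), 385–408.

[P4] Pop, F., Elementary equivalence versus isomorphism, II, Algebra Number Theory **11** (2017), 2091–2111.

[R] Rumely, R., Undecidability and definability for the theory of global fields, Trans. Amer. Math. Soc. **262** (1980), 195–217.

[S1] Serre, J.-P., *Groupes algébriques et corps de classes*, Hermann, Paris 1959.

[S2] Serre, J.-P., Sur les groupes de congruence des variétés abéliennes I, II, Izv. Akad. Nauk SSSR **28** (1964) and **35** (1971).

[T] Topaz, A., Reconstructing function fields from rational quotients of mod-$\ell$ Galois groups, Math. Ann. **366** (2016), 337–385.

[U] Uchida, K., Isomorphisms of Galois groups of algebraic function fields, Ann. of Math. **106** (1977), 589–598.
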